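\documentclass[11pt]{article}
\usepackage{fullpage,microtype,amsmath,amssymb,amsthm,paralist,algorithm,hyperref}

\newcommand{\eps}{\epsilon}
\newcommand{\eqdef}{\stackrel{\rm def}{=}}
\newcommand{\poly}{{\rm poly}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calG}{{\cal G}}
\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{fact}{Fact}

\title{A Centralized Local Algorithm for Linear-Size Spectral Sparsification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{spectral sparsifier} is a reweighted subgraph that preserves the Laplacian quadratic form, and hence every cut, up to a factor of $1\pm\eps$.
Every graph has one with linearly many edges, but the known constructions process the graph as a whole.
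We show that such a sparsifier can be accessed in the Centralized Local model, where the weight of each edge has to be determined on its own, from a small part of the input.

For every unweighted $n$-vertex graph of maximum degree $\Delta$ and every constant $\delta>0$, we provide access to a spectral sparsifier with $O(n\eps^{-2}\log^3(1/\eps))$ edges, using $\poly(\Delta\log n)\cdot n^{1/2+\delta}$ queries per edge.
The size does not depend on $\Delta$ and is optimal up to the factor $\log^3(1/\eps)$.
The exponent $1/2$ cannot be lowered, even if only connectivity is to be preserved.
Earlier local algorithms for arbitrary graphs preserve connectivity and distances, but not cuts.
Our sparsifier is an independent sample of the edges, followed by a local repair of a small fraction of them.
\end{abstract}

\section{Introduction}

A massive graph is often replaced by a sparse subgraph before anything else is computed on it.
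If the subsequent computation looks at few edges, then constructing the entire subgraph is wasteful.
The Centralized Local model~\cite{RTVX}, also known as the model of local computation algorithms, asks instead for query access to the output.
Each request is served by inspecting a small part of the input, and different requests are coordinated only through shared randomness.

Levi, Ron, and Rubinfeld~\cite{LRR14} introduced the problem of providing such access to a sparse \emph{connected} spanning subgraph.
Lenzen and Levi~\cite{LL18} gave the first sublinear solution for arbitrary bounded-degree graphs.
It makes $\tilde O(n^{2/3})$ queries and also preserves distances up to polylogarithmic factors.
These guarantees say little about cuts, flows, or random walks, since a cut with linearly many edges may be represented by a single one.

In this work, we ask for the much stronger guarantee of spectral sparsification~\cite{ST11}.

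\begin{defn}
A \emph{local spectral sparsification algorithm of size $S$} is given $n$, $\Delta$, $\eps$, a shared random string, and query access to the incidence lists of a connected simple graph $G=(V,E)$ with $n$ vertices and degrees at most $\Delta$.
On input $e\in E$, it returns a weight $\omega_e\ge0$ that is a function of $G$, $e$, and the random string.
With high probability (w.h.p.),\footnote{Throughout, this means with probability $1-O(n^{-5})$. The exponent affects only constants.}
\begin{enumerate}
\item for all $x\in\R^V$,
$\ \sum_{\{u,v\}\in E}\omega_{\{u,v\}}(x_u-x_v)^2\in(1\pm\eps)\sum_{\{u,v\}\in E}(x_u-x_v)^2$, and
\item at most $S$ edges have nonzero weight.
\end{enumerate}
\end{defn}

Batson, Spielman, and Srivastava~\cite{BSS12} proved that $O(n/\eps^2)$ edges always suffice, which is optimal.
Independent sampling of the edges is much closer to a local procedure, but needs $\Theta(n\log n/\eps^2)$ edges~\cite{BK96,SS11}.
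On graphs of degree below $\log n$, the usual setting of local algorithms, this bound is vacuous.
Thus there are two obstacles.
We must recognize locally which edges can be sampled safely, and we must remove the factor $\log n$ without global coordination.

\subsection{Our Contribution}

For all $\eps,\delta\in(0,1/2)$, we give a local spectral sparsification algorithm with
\[
\text{size}\quad O\!\left(\frac{n}{\delta\eps^2}\log^3\frac1{\delta\eps}\right)
\qquad\text{and query complexity}\quad \poly(\Delta\log n)\cdot n^{1/2+\delta}
\]
(Theorem~\ref{thm:main}).
All hidden constants are absolute, and no expansion or other structure is assumed.
For fixed $\eps$ and $\delta$, the size is $O(n)$ regardless of $\Delta$.
To our knowledge, this is the first sublinear local algorithm even for cut sparsifiers.

The exponent is optimal up to $\delta$.
A sparsifier is connected, and local access to a connected spanning subgraph with $o(m)$ of the $m$ edges requires $\Omega(\min\{\sqrt n,n^2/m\})$ queries, already on regular graphs~\cite{PRVY19}.
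For $\Delta=\Theta(\log n)$, this is $\Omega(\sqrt n)$.

The algorithm rests on the following ideas.
\begin{compactitem}
\item We represent each edge by its \emph{profile}, which lists the differences between the distributions of random walks from its two endpoints.
The squared length of the profile is the effective resistance of the edge, up to a factor of two.
\item The late part of a profile is sensitive to distant parts of the graph.
It is negligible whenever the two walks become close in total variation after $\poly(\Delta\log n)$ steps.
This holds for almost all edges and can be verified with about $\sqrt n$ queries.
\item Typical profiles are \emph{approximately sparse at every scale}: all but a $K^{-\Omega(1)}$ fraction of the squared length lies on $K$ coordinates.
We prove that, for such vectors, every possible sampling error is a combination of local \emph{tests}, and that there are few tests around each edge.
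This is the core of the paper. It replaces the union bound that causes the factor $\log n$.
\item We halve the edge set repeatedly by fair coin flips.
When a test accumulates too much error, we freeze its remaining edges.
Long chains of such events are unlikely, so the weight of an edge can be found by inspecting about $n^\delta$ other edges.
\end{compactitem}

We treat unweighted inputs only, and we do not optimize the large exponent in $\poly(\Delta\log n)$ or the length of the random string.
Whether size $O(n/\eps^2)$ is achievable with $\poly(\Delta\log n)\sqrt n$ queries remains open.

\subparagraph*{Relation to Independent Sampling.}
The proof also says something about sparsification itself.
Sample the edges of a simple graph independently, with probabilities proportional to approximate effective resistances and a large \emph{constant} oversampling factor.
In general, the result is not even connected.
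Our construction makes it a spectral sparsifier by changing the weights of a number of edges that is, in expectation, a small fraction of the sample size.

\subsection{Related work}

Local access to connected subgraphs with $(1+\eps)n$ edges requires $\Omega(\sqrt n)$ queries~\cite{LRR14}.
The approach of Lenzen and Levi~\cite{LL18} was extended to spanners by Parter et al.~\cite{PRVY19} and Arviv et al.~\cite{ACLP23}.
The latter obtain stretch $O(k^2)$ and $\tilde O(n^{1+1/k})$ edges with $O(n^{2/3}\Delta^2)$ queries.
On bounded-degree expanders, Peng and Wang~\cite{PW26} provide access to a spanning tree with $\tilde O(\sqrt n)$ queries.

Sparsifiers can be derived from spanners of random subgraphs~\cite{KP12}, at the price of polylogarithmic factors in the size.
Lee~\cite{Lee14} gave a sublinear-time construction with additive error.
Linear size has been achieved by potential functions, semidefinite programming, and discrepancy theory (e.g.,~\cite{BSS12,LS17,RR20}), all of which operate on the full matrix.

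The closest precursor of our analysis is the union bound over connected vertex sets of Bilu and Linial~\cite{BL06}.
Bansal, Svensson, and Trevisan~\cite{BST19} combined it with repeated halving to obtain linear-size sparsifiers with \emph{additive} error.
A multiplicative guarantee must also cover vectors of very small energy, which is why our tests have many scales.

We use several other known ideas.
Telescoping a square over precisions is borrowed from work on restricted isometries~\cite{RV08,HR16}, and our approximations use the perceptron argument~\cite{Nov62}.
Freezing goes back to Beck~\cite{Beck91} and was used locally in~\cite{RTVX}.
The entropy argument in Lemma~\ref{lem:late} follows~\cite{EK10,BDKY15}, and the estimator in Lemma~\ref{lem:estimate} is the bidirectional estimator of~\cite{BaL15,LBG15}.

\section{Preliminaries}\label{sec:prel}

A query returns the $i^{\rm th}$ neighbor of a vertex, or reports that there is none.
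We write $m=|E|$, $d_v$ for degrees, and $d(u,v)$ for distances.
We assume that $2\le\Delta\le n$ and that $n$ exceeds a suitable constant.
The symbol $\poly$ without an argument stands for $(\Delta\log n)^{O(1)}$, and $\|\cdot\|$ is the Euclidean norm.

For $e=\{u,v\}$ with $u<v$, let $b_e\eqdef\one_u-\one_v$, and let $B$ be the matrix with rows $b_e$.
The Laplacian is $L=B^\top B$.
The matrix $\Pi\eqdef BL^+B^\top$ is the orthogonal projection onto the image of $B$ and has trace $n-1$.
Let $D$ be the diagonal matrix of degrees and $P\eqdef I-\frac12LD^{-1}$.
Then $p^t_u\eqdef P^t\one_u$ is the distribution of the lazy random walk from $u$ after $t$ steps, and $d_up_u^t(w)=d_wp_w^t(u)$.
The symmetric matrix $N\eqdef D^{-1/2}PD^{1/2}$ has eigenvalues $1=\mu_1>\mu_2\ge\dots\ge\mu_n\ge0$.
We need two published bounds, valid for all connected simple graphs and all $t\ge1$.

\begin{fact}[Lyons and Oveis Gharan~\cite{LO18}]\label{fact:trace}
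$\sum_{i\ge2}\mu_i^t=O(n\,t^{-1/3})$, with an absolute constant.
\end{fact}

\begin{fact}[Carne~\cite{Car85}, Varopoulos~\cite{Var85}]\label{fact:cv}
$p_u^t(w)\le2\sqrt{d_w/d_u}\,\exp(-d(u,w)^2/(2t))$.
\end{fact}

\subparagraph*{Truncated diffusion.}
Fix a vertex $w$ and a threshold $\theta\in(0,1)$.
Let $h_0=\one_w$, and split $P^\top h_{t-1}=h_t+\bar h_t$, where $h_t$ receives the entries that are at least $\theta$ and $\bar h_t$ receives the others.
By induction,
\begin{equation}\label{eq:push}
p_u^t(w)=h_t(u)+\sum_{s=1}^t\langle p_u^{t-s},\bar h_s\rangle,
\qquad\text{and so}\qquad 0\le p_u^t(w)-h_t(u)\le t\theta .
\end{equation}
As $P^\top$ preserves $\sum_ud_uh(u)$, the degrees in $\supp h_t$ sum to at most $\Delta/\theta$.
Hence $t$ steps take $O(t\Delta^2/\theta)$ queries.

\subparagraph*{Counting connected families.}
Consider countably many objects $g$, each with a nonempty finite support and a cost $c(g)$.
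An object \emph{covers} the elements of its support.
Two objects \emph{overlap} if their supports intersect, and a finite set of objects is \emph{connected} if its overlap graph is.
A \emph{chain from $e$} is a sequence of objects in which the first covers $e$ and consecutive ones overlap.
The cost of a set or chain is the sum of the costs of its members.
The following is the tree-counting bound behind~\cite{KP86}.

\begin{lem}\label{lem:tree}
Suppose that $\sum_{g\text{ covers }e}\exp(\kappa|\supp g|-c(g))\le\kappa$ for all $e$.
Then, for all $e$, the sum of $\exp(-\text{cost})$ over the connected sets covering $e$ is at most $\kappa$.
The same holds for the chains from $e$.
\end{lem}
\begin{proof}
Consider rooted trees labeled by objects, where siblings have distinct labels and each child overlaps its parent.
Give a tree the weight $\exp(-\text{total cost})$.
By induction on the height, the trees with root $g$ have total weight at most
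\[
\exp(-c(g))\prod_{g'\text{ overlaps }g}\bigl(1+\exp(\kappa|\supp g'|-c(g'))\bigr)\le\exp(\kappa|\supp g|-c(g)).
\]
Hence the trees whose root covers $e$ have total weight at most $\kappa$.
A chain from $e$ is such a tree, and a connected set covering $e$ is spanned by one.
\end{proof}

\section{Halving the Edges under a Promise}\label{sec:promise}

We first show how to halve a set $A$ of at most $n^2$ edges that are represented by approximately sparse vectors.
Fix $\beta\ge8$ and $\Lambda\ge4$.
Let $\beta_k\eqdef\beta^{2^k}$, let $J\ge0$ be minimal with $\beta_J\ge\ln^4n$, and put
\[
K_k\eqdef\beta_k^{75}\quad(k\le J),\qquad K_{J+1}\eqdef n^2\beta_{J+1}^{75},\qquad
\kappa_k\eqdef K_k^{-3},\qquad \nu_k\eqdef10^{-k}.
\]
We are promised finite matrices $M_0,\dots,M_{J+1}$, with rows indexed by $A$, such that
\begin{compactitem}
\item[(P1)] each row of $M_k$ has squared norm at most $1/\beta_k$, and
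\item[(P2)] each row and each column of $M_k$ has at most $K_k$ nonzero entries.
\end{compactitem}
By Cauchy--Schwarz, $\|M_ky\|^2\le K_k\|y\|^2$.
The local algorithm will not know $M_{J+1}$.

Call $a\in\R^A$ \emph{admissible} if $\|a\|\le2$ and $a=\sum_kM_ky_k$ with all $\|y_k\|\le1$.
Our goal is a vector $\sigma\in\{-1,0,1\}^A$ with few zeros such that $\sum_e\sigma_ea_e^2$ is small for all admissible $a$.

\subsection{The Underlying Tests}

Atoms, tiles, and patterns each have a cost and a \emph{value}, which is a function $A\to\R^2$.
Their support is that of the value.
Objects with different descriptions count as different.

\subparagraph*{Atoms.}
A \emph{$k$-atom} is given by a \emph{center} $e\in A$ whose row in $M_k$ is nonzero, a coordinate $i\in\{1,2\}$, and an integer $j\ne0$.
Its value is $j\,(\nu_k\beta_k/3)\,M_kM_k^\top\one_e$ in coordinate $i$ and zero in the other coordinate.
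Its cost is $6|j|\ln K_k$.

\subparagraph*{Patterns.}
We proceed from $k=J+1$ down to $k=0$.
The \emph{$k$-tiles} are the $k$-atoms and, if $k\le J$, the $(k+1)$-patterns of nonzero value.
When a $(k+1)$-pattern is used as a tile, its cost is increased by $\kappa_k$ times the size of its support.
A \emph{$k$-pattern} is a connected set of $k$-tiles, and its cost is their total cost.
Its value is obtained by adding their values and applying $\Theta_k$, which replaces each number of absolute value at most $2\nu_k$ by zero.

\subparagraph*{Tests.}
Define
\[
F(p,q)\eqdef\begin{cases}p^2-4q^2&\text{if }|p|\le\beta\text{ and }|p-2q|\le9,\\0&\text{otherwise.}\end{cases}
\]
Note that $|F|=O(\beta)$ and $F(0,0)=0$.
Applying $F$ pointwise to the value of a $0$-pattern gives a vector $g\in\R^A$.
If $g\neq0$, we call it a \emph{test}.
Its cost $c(g)$ is the cost of the pattern plus $\kappa_0|\supp g|$.
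In particular, $c(g)\ge1$.

\begin{lem}\label{lem:kraft}
For each $e\in A$, the sum of $\exp(-\text{cost})$ over the $k$-patterns with a tile covering $e$ is at most $\kappa_k$.
The corresponding sum over the chains of tests from $e$ is at most $\kappa_0$.
\end{lem}
\begin{proof}
We use downward induction on $k$ and verify the hypothesis of Lemma~\ref{lem:tree} for the $k$-tiles, with $\kappa=\kappa_k$.
The symmetric matrix $M_kM_k^\top$ has at most $K_k^2$ nonzero entries per row.
So the atoms contribute at most
\[
4K_k^2\exp(\kappa_kK_k^2)\sum_{j\ge1}K_k^{-6j}\le\kappa_k/2 .
\]
For a $(k+1)$-pattern, the added cost cancels the support term.
These tiles therefore contribute at most $\kappa_{k+1}\le\kappa_k/2$.
This proves the first claim.
By the same cancellation, the tests satisfy the hypothesis with $\kappa=\kappa_0$.
\end{proof}

\subsection{The Signs}

Let $s_e$, $e\in A$, be independent uniform signs.
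The \emph{threshold} of a test is $\theta_g\eqdef2\|g\|\sqrt{\Lambda c(g)}$.
A \emph{run} with a family $\calG$ of tests processes the edges in lexicographic order, as follows.
\begin{compactenum}
\item If a test covering the current edge $e$ has fired, set $\sigma_e=0$. Otherwise, set $\sigma_e=s_e$.
\item A test $g\in\calG$ \emph{fires} as soon as the sum of $\sigma_fg_f$ over the processed edges $f$ exceeds $\theta_g$ in absolute value.
\end{compactenum}
We define $\sigma$ by the \emph{global run}, which uses all tests.
The sum of a test does not change after it fires, so every test satisfies
\begin{equation}\label{eq:test}
|\langle\sigma,g\rangle|\le\theta_g+\|g\|\le3\|g\|\sqrt{\Lambda c(g)}.
\end{equation}

\subsection{Sparsity and Locality}

\begin{lem}\label{lem:fire}
Let $g_1,\dots,g_r$ be tests with disjoint supports, and assign to each of them a run with a fixed family.
All runs use the same signs $s$.
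The probability that each $g_i$ fires in its run is at most $\prod_i2\exp(-2\Lambda c(g_i))$.
In particular, $\Pr[\sigma_e=0]\le\kappa_0$.
\end{lem}
\begin{proof}
Let $S_i$ be the final sum of $g_i$ in its run, and let $\lambda_i=\theta_{g_i}/\|g_i\|^2$.
For a fixed choice of signs $\pm$, the variable $Z=\sum_i\pm\lambda_iS_i$ is the final value of a martingale.
Its increment at $e\in\supp g_i$ is at most $\lambda_i|(g_i)_e|$ in absolute value.
Hence $\Exp[\exp Z]\le\exp(\sum_i\lambda_i^2\|g_i\|^2/2)$.
If all $g_i$ fire, then $Z\ge\sum_i\lambda_i\theta_{g_i}$ for one of the $2^r$ choices.
Markov's inequality gives the first claim.
The second follows by summing over the tests covering $e$ and using Lemma~\ref{lem:kraft}.
\end{proof}

Let $\rho\eqdef20\ln n/\Lambda$.
Let $\calG_e$ consist of the tests that occur in some chain from $e$ of cost at most $\rho$.
The run with $\calG_e$ is the \emph{local run} of $e$.

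\begin{lem}\label{lem:agree}
With probability at least $1-n^{-10}$, the local run of $e$ and the global run agree on $e$.
\end{lem}
\begin{proof}
Suppose that the runs disagree on an edge $f$.
Then some test $g$ covering $f$ fired before $f$ was processed in one run, but not in the other.
Either $g\notin\calG_e$, or the runs disagree on an earlier edge of $\supp g$.
Starting with $f=e$ and repeating, we find a chain from $e$ that ends outside $\calG_e$ and whose tests each fire in at least one of the two runs.
Take a shortest such chain.
Its cost $c$ exceeds $\rho$, and its non-consecutive members have disjoint supports.

Now fix a chain with the last two properties.
Apply Lemma~\ref{lem:fire} to its odd members and to its even members, taking a union bound over the assignments to the two runs.
By the geometric mean of the two bounds, all members fire with probability at most
\[
\prod_g\bigl(4\exp(-2\Lambda c(g))\bigr)^{1/2}\le\exp(-(\Lambda-1)c)\le\exp(-c)\exp(-(\Lambda-2)\rho).
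\]
Lemma~\ref{lem:kraft} bounds the sum over all chains by $\exp(-(\Lambda-2)\rho)\le n^{-10}$.
\end{proof}

For $k\le J$, join two edges by a \emph{link} of length $3\ln K_k$ if their rows in $M_k$ have a nonzero entry in a common column.
Shortest paths along links define the \emph{link distance} on $A$.

\begin{lem}\label{lem:ball}
At most $2\exp(2\rho)$ edges are within link distance $2\rho$ of $e$.
Their signs $s_f$ and their rows in $M_0,\dots,M_J$ determine the outcome of the local run at $e$.
It can be computed from them with $(K_J\exp\rho)^{O(1)}$ operations.
\end{lem}
\begin{proof}
Each edge has at most $K_k^2$ links due to $M_k$, and $\sum_kK_k^2\cdot K_k^{-3}\le1/2$.
So the sum of $\exp(-\text{length})$ over all walks from $e$ is at most $2$, which gives the first claim.

Consider a chain from $e$ of cost at most $\rho$.
The atoms that occur in it, at any depth of nesting, form a connected set that covers $e$ and has cost at most $\rho$.
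None is a $(J+1)$-atom, as such an atom costs at least $12\ln n>\rho$.
The support of any other atom contains its center, consists of edges linked to the center, and has diameter at most the atom's cost.
Thus all centers are within distance $\rho$ of $e$.
The value of any atom of cost at most $\rho$ with such a center is determined by the rows within distance $2\rho$.

We list $\calG_e$ by building patterns and chains from these atoms, one tile or test at a time, discarding those of cost above $\rho$.
By Lemma~\ref{lem:kraft}, at most $\exp\rho$ objects remain for each edge and each level.
\end{proof}

\subsection{Approximation}

We now show that the tests account for every possible error.
Write $a^2$ for the entrywise square of $a$.

\begin{lem}\label{lem:decomp}
For each admissible $a$, there are countably many tests $g_i$ and coefficients $\alpha_i>0$ with
\[
\Bigl\|a^2-\sum_i\alpha_ig_i\Bigr\|_1=O(1/\beta),\qquad
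\sum_i\alpha_i\|g_i\|^2=O(\log\beta),\qquad
\sum_i\alpha_ic(g_i)=O\Bigl(\frac{\log^2\beta}{\beta}\Bigr).
\]
\end{lem}
\begin{proof}
Write $a=\sum_kM_ky_k$ and $a^{(k)}=\sum_{j\ge k}M_jy_j$.
Since $a^{(k+1)}=a-\sum_{j\le k}M_jy_j$, we have $\|a^{(k+1)}\|^2=O(K_k)$.
Below, $\eta$ ranges over all numbers $2^j$ with $j\in\mathbb Z$.
We approximate $a$ to precision $O(\eta)$ by patterns and then telescope over $\eta$.

\medskip\noindent\emph{Approximating one level.}
Fix $\eta$ and $k$, and let $h=\eta\nu_k/3$.
Call an entry of $y_k$ \emph{small} if its absolute value is below $h/K_k$, \emph{large} if it is above $\eta K_k^2$, and \emph{medium} otherwise.
Let $W_\eta$ be the set of edges whose row in some $M_k$ is nonzero at a large entry of $y_k$.
By (P2),
\begin{equation}\label{eq:wild}
\sum_\eta\eta^2|W_\eta|\le\sum_kK_k\sum_q\ \sum_{\eta<|y_k(q)|/K_k^2}\eta^2=O\Bigl(\sum_kK_k^{-3}\Bigr)=O(\beta^{-3}).
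\end{equation}
The small entries contribute at most $h$ to each entry of $M_ky_k$.

Let $y_k^\eta$ be the medium part of $y_k$, and start with $z=0$.
While some entry $e$ of $M_k(y_k^\eta-z)$ exceeds $h$ in absolute value, add $\pm h\beta_kM_k^\top\one_e$ to $z$, using the sign of that entry.
By (P1), each step decreases $\|y_k^\eta-z\|^2$ by at least $2h^2\beta_k-h^2\beta_k$.
So the number of steps is $n_k^\eta\le\|y_k^\eta\|^2/(h^2\beta_k)$.
Each entry of $y_k$ is medium for $O(\log K_k)$ values of $\eta$, and therefore
\begin{equation}\label{eq:steps}
\sum_\eta\eta^2n_k^\eta=O\bigl(100^k\beta_k^{-1}\log K_k\bigr).
\end{equation}
Let $v_k^\eta=M_kz/\eta$ for the final $z$.
Placed in either coordinate, it is a sum of $k$-atoms with distinct centers and total cost at most $6n_k^\eta\ln K_k$.
Outside $W_\eta$, it differs from $M_ky_k/\eta$ by at most $2\nu_k/3$ in each entry.

\medskip\noindent\emph{Combining the levels.}
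Let $\psi^\eta_{J+2}=0$ and $\psi^\eta_k=\Theta_k(\psi^\eta_{k+1}+v^\eta_k)$.
We claim that, for $e\notin W_\eta$,
\begin{equation}\label{eq:psi}
|\psi_k^\eta(e)-a^{(k)}_e/\eta|\le3\nu_k,\qquad\text{and}\qquad
\psi_k^\eta(e)=0\ \text{ if }|a^{(k)}_e|\le\eta\nu_k .
\end{equation}
Indeed, by downward induction, the error before applying $\Theta_k$ is at most $3\nu_{k+1}+2\nu_k/3\le\nu_k$, and both statements follow.
By~\eqref{eq:wild} and~\eqref{eq:psi},
\begin{equation}\label{eq:supp}
\sum_\eta\eta^2|\supp\psi_k^\eta|=O\bigl(1+100^k\|a^{(k)}\|^2\bigr).
\end{equation}

The pair $\Psi_k^\eta=(\psi_k^\eta,\psi_k^{2\eta})$ is a sum of $k$-patterns with disjoint supports.
To see this by induction, take as tiles the nonzero patterns of $\Psi^\eta_{k+1}$, the atoms of $v_k^\eta$ in the first coordinate, and the atoms of $v_k^{2\eta}$ in the second.
Then split these tiles into connected components.
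Consequently, $F(\Psi_0^\eta)$ is a sum of tests with disjoint supports.
We give these tests the coefficient $\eta^2$, for every $\eta$.

\medskip\noindent\emph{The cost.}
The tests for a fixed $\eta$ have total cost at most
\[
\kappa_0|\supp\Psi_0^\eta|+\sum_k\Bigl(6(n_k^\eta+n_k^{2\eta})\ln K_k+\kappa_k|\supp\Psi_{k+1}^\eta|\Bigr).
\]
By~\eqref{eq:steps}, \eqref{eq:supp}, and $\kappa_k\|a^{(k+1)}\|^2=O(K_k^{-2})$, we get
\[
\sum_i\alpha_ic(g_i)=O\Bigl(\sum_{k\le J+1}\frac{100^k\log^2K_k}{\beta_k}\Bigr)
=O\Bigl(\sum_{k\ge0}\frac{400^k\log^2\beta}{\beta^{2^k}}+\frac{100^J\log^2n}{\beta_J^2}\Bigr).
\]
The series is $O(\beta^{-1}\log^2\beta)$.
The last term is $O(1/\beta)$, because $100^J$ and $\log^2n$ are both $O(\sqrt{\beta_J})$.

\medskip\noindent\emph{The telescoping sum.}
Fix $e$.
Let $q_\eta=\psi_0^\eta(e)$ if $e\notin W_\eta$.
Otherwise, let $q_\eta=a_e/\eta$ if $\eta<|a_e|$, and $q_\eta=0$ if not.
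In all cases $|q_\eta-a_e/\eta|\le3$, and $q_\eta=0$ for $\eta\ge|a_e|$.
Hence $|q_\eta-2q_{2\eta}|\le9$ and
\[
a_e^2=\sum_{\eta<|a_e|}\eta^2(q_\eta^2-4q_{2\eta}^2),
\]
where the term for $\eta$ is $O(\eta|a_e|)$.
This term equals $\eta^2F(q_\eta,q_{2\eta})$ unless $|q_\eta|>\beta$, which implies $\eta<2|a_e|/\beta$.
Moreover, $F(q_\eta,q_{2\eta})\ne0$ only if $|a_e|/(\beta+3)\le\eta<|a_e|$.
It follows that
\[
\Bigl|a_e^2-\sum_\eta\eta^2F(q_\eta,q_{2\eta})\Bigr|=O(a_e^2/\beta),\qquad
\sum_\eta\eta^2F(q_\eta,q_{2\eta})^2=O(a_e^2\log\beta).
\]
Sum these bounds over $e$, and replace $(q_\eta,q_{2\eta})$ by $\Psi_0^\eta(e)$.
The replacement affects only $e\in W_\eta\cup W_{2\eta}$.
By~\eqref{eq:wild} and $|F|=O(\beta)$, it changes each total by $O(1/\beta)$.
This proves the first two bounds of the lemma.
\end{proof}

\begin{cor}\label{cor:error}
For every outcome of $s$ and every admissible $a$,
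$\ |\sum_e\sigma_ea_e^2|=O\bigl((\Lambda\beta^{-1}\log^3\beta)^{1/2}\bigr)$.
\end{cor}
\begin{proof}
By~\eqref{eq:test} and Cauchy--Schwarz, the sum is at most
\[
\Bigl\|a^2-\sum_i\alpha_ig_i\Bigr\|_1+3\sqrt\Lambda\,\Bigl(\sum_i\alpha_i\|g_i\|^2\Bigr)^{1/2}\Bigl(\sum_i\alpha_ic(g_i)\Bigr)^{1/2}.
\]
Now apply Lemma~\ref{lem:decomp}.
\end{proof}

\section{The Construction for General Graphs}\label{sec:general}

We show that almost all edges of any graph satisfy the promise, and then apply Section~\ref{sec:promise} repeatedly.

\subsection{Edge Profiles}

The \emph{profile} of $e=\{u,v\}$, $u<v$, is the vector with entries
\[
\phi_e(t,w)\eqdef\frac{p_u^t(w)-p_v^t(w)}{\sqrt{d_w}}\qquad(t\ge0,\ w\in V).
\]
Let $\Phi$ be the matrix with rows $\phi_e$, and let $\phi_e^{\ge t}$ be the part of $\phi_e$ at times $t$ and later.
For $z\perp\one$, expand $D^{-1/2}z$ in the eigenbasis of $N$.
As $\sum_t\mu^{2t}=1/(1-\mu^2)$ lies between $1/(2-2\mu)$ and $1/(1-\mu)$ for $\mu\in[0,1)$,
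\begin{equation}\label{eq:energy}
z^\top L^+z\le\sum_{t\ge0}\|D^{-1/2}P^tz\|^2\le2z^\top L^+z .
\end{equation}

\begin{lem}\label{lem:profile}
(a) For each $x\in\R^V$, there is a $y$ with $\Phi y=Bx$ and $\|y\|\le\|Bx\|$.\\
(b) Each column of $\Phi$ has squared norm at most $2$, and $\sum_e\|\phi_e\|^2\le2n$.\\
(c) For $t\ge1$, $\sum_e\|\phi_e^{\ge t}\|^2=O(n\,t^{-1/3})$.
\end{lem}
\begin{proof}
By~\eqref{eq:energy}, $\Pi\preceq\Phi\Phi^\top\preceq2\Pi$.
This gives (b), and it gives (a) with $y=\Phi^\top(\Phi\Phi^\top)^+Bx$.
Since $D^{-1/2}LD^{-1/2}=2(I-N)$, the sum in (c) equals
$\sum_{s\ge t}\sum_{i\ge2}2(1-\mu_i)\mu_i^{2s}\le2\sum_{i\ge2}\mu_i^{2t}$.
Apply Fact~\ref{fact:trace}.
\end{proof}

The next lemma gives a certificate that the late part of an individual profile is small, and shows that most edges have one.

\begin{lem}\label{lem:late}
For $T\ge1$, let $z_e\eqdef P^Tb_e$. Then
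\[
\|\phi_e^{\ge T}\|=O\bigl((T\ln(nT))^{1/4}\|z_e\|_1+1/T\bigr)
\qquad\text{and}\qquad
\sum_e\|z_e\|_1^2\le\frac{8m\ln n}{T}.
\]
\end{lem}
\begin{proof}
Let $e=\{u,v\}$ and $x^\top Lx=1$.
By Cauchy--Schwarz along a shortest path, $|x_w-x_u|\le\sqrt{d(u,w)}$.
Let $\ell=1+\sqrt{2T\ln(n^2T)}$.
If $d(u,w)>\ell$, then Fact~\ref{fact:cv} gives $|z_e(w)|\le2n^{-3/2}/T$.
As the entries of $z_e$ sum to zero,
\[
\langle z_e,x\rangle=\sum_wz_e(w)(x_w-x_u)\le\sqrt\ell\,\|z_e\|_1+2/T .
\]
The maximum of the left side over $x$ is $(z_e^\top L^+z_e)^{1/2}$, so~\eqref{eq:energy} proves the first bound.

For the second, let $H_t=\sum_u\frac{d_u}{2m}H(p_u^t)\in[0,\ln n]$, where $H$ is entropy in nats.
The distribution $p_u^{t+1}$ is the mixture $\frac12p_u^t+\frac1{2d_u}\sum_{v\sim u}p_v^t$.
Its entropy exceeds the average entropy of the components by their average divergence from it.
By Pinsker's inequality, this excess is at least
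\[
\frac1{4d_u}\sum_{v\sim u}\bigl(\|p_u^t-p_u^{t+1}\|_1^2+\|p_v^t-p_u^{t+1}\|_1^2\bigr)
\ge\frac1{8d_u}\sum_{v\sim u}\|p_u^t-p_v^t\|_1^2 .
\]
Averaging over $u$ yields $H_{t+1}-H_t\ge\frac1{8m}\sum_e\|P^tb_e\|_1^2$.
Sum over $t<T$, and use that $\|P^tb_e\|_1$ does not increase with $t$.
\end{proof}

\subsection{The Weights}

Let $\gamma\eqdef(\Delta\ln n)^{-300}$.

\subparagraph*{First Step.}
For a sufficiently large $T=\poly$, estimate each $\|z_e\|_1$ to within $T^{-1/3}$.
Lemma~\ref{lem:estimate} will do this w.h.p.; in this section, we fix correct estimates.
Call $e$ \emph{certified} if its estimate is at most $2T^{-1/3}$.
By Lemma~\ref{lem:late} and the choice of $T$, certified edges satisfy
$\|\phi_e^{\ge T}\|^2=O(T^{-1/6}\sqrt{\ln(nT)})\le\gamma/2$,
and at most $8mT^{-1/3}\ln n\le n$ edges are not certified.

\subparagraph*{Second Step.}
Run the truncated diffusion from $u$ with threshold $\theta=\gamma/(8\Delta T^2)$, and set $\tilde p_u^t(w)=d_wh_t(w)/d_u$ for $t<T$.
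By~\eqref{eq:push} and reversibility, $0\le\tilde p_u^t\le p_u^t$, and the entries differ by at most $\Delta T\theta$.
Hence $\|p_u^t-\tilde p_u^t\|^2\le\Delta T\theta$.
Define $\tilde\phi_e$ like $\phi_e$, using $\tilde p$ for $t<T$ and zero for $t\ge T$.
Then
\begin{equation}\label{eq:close}
\|\phi_e-\tilde\phi_e\|^2\le4\Delta T^2\theta+\gamma/2=\gamma\qquad\text{for certified }e.
\end{equation}
For certified $e$, let $r_e$ be $\|\tilde\phi_e\|^2$ rounded up to a power of two.
The entries at time $0$ show that $r_e\ge1/\Delta$.
By Lemma~\ref{lem:profile}(b) and~\eqref{eq:close}, $\sum_er_e=O(n)$.

\subparagraph*{Third Step.}
Let $C$ be a large absolute constant, and let $c>0$ be sufficiently small in terms of $C$.
Let $\tau^*$ be $c\,\delta\eps^2/\ln^3(1/(\delta\eps))$, rounded down to a power of two.
Initially, all weights are $1$.
We perform one \emph{round} for each power of two $\tau\in[1/\Delta,\tau^*]$, in increasing order.
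Round $\tau$ uses fresh signs $s_{e,\tau}$ and the parameters of Section~\ref{sec:promise} for
\[
\beta=1/\tau,\qquad\Lambda=\Lambda_\tau\eqdef(C/\delta)\sqrt{\tau^*/\tau}.
\]
Since $\beta_J\le\max\{\Delta,\ln^8n\}$, we have
\begin{equation}\label{eq:gamma}
\Delta\gamma\le\beta_J^{-36}/4 .
\end{equation}

A certified edge is a \emph{candidate} in round $\tau$ if $r_e\le\tau$ and $s_{e,\tau'}=1$ in all rounds $\tau'$ with $r_e\le\tau'<\tau$.
For $r_e\le\tau$, put $\hat\omega_e\eqdef\tau/r_e\le\Delta$.
These edges are candidates independently, with probabilities $1/\hat\omega_e$.
The \emph{level} of an entry of $\sqrt{\hat\omega_e}\,\tilde\phi_e$ is the least $k\le J$ such that its absolute value is at least $\beta_k^{-18}$, or $J+1$ if there is no such $k$.
A candidate is \emph{regular} if
\begin{compactitem}
\item[(R1)] for $1\le k\le J+1$, the squares of its entries of level at least $k$ sum to at most $1/(4\beta_k)$, and
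\item[(R2)] for $k\le J$, in each column where it has an entry of level $k$, at most $K_k$ candidates have one.
\end{compactitem}

The round first \emph{freezes} all irregular candidates. A frozen edge keeps its current weight forever.
Let $A$ be the set of candidates that are not frozen, now or from an earlier round.
For $k\le J$, let row $e$ of $M_k$ consist of the entries of level $k$.
Let row $e$ of $M_{J+1}$ be the remainder, so that the $J+2$ rows sum to $\sqrt{\hat\omega_e}\,\phi_e$.
We express the rows of $M_{J+1}$ in an orthonormal basis of their span.
Obtain $\sigma$ from the global run.
Freeze each $e\in A$ with $\sigma_e=0$, and multiply the weight of every other $e\in A$ by $1+\sigma_e$.
By induction, each $e\in A$ enters the round with weight $\hat\omega_e$.

\begin{lem}\label{lem:promise}
These matrices satisfy (P1) and (P2). This remains true if $A$ is replaced by the set of all regular candidates.
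\end{lem}
\begin{proof}
We have $\hat\omega_e\|\tilde\phi_e\|^2\le\tau$.
This gives (P1) for $k=0$, and shows that a row has at most $\beta_k^{36}$ entries of level $k\le J$.
Condition (R1) gives (P1) for $1\le k\le J$, and (R2) bounds the columns.
By (R1), \eqref{eq:close}, and~\eqref{eq:gamma}, a row of $M_{J+1}$ has norm at most $(4\beta_{J+1})^{-1/2}+\sqrt{\Delta\gamma}\le\beta_{J+1}^{-1/2}$.
Finally, $M_{J+1}$ has at most $n^2$ rows and columns.
\end{proof}

\subsection{Sparsity}

\begin{lem}\label{lem:frozen}
In expectation, round $\tau$ freezes $O(\tau n)$ edges.
\end{lem}
\begin{proof}
All sums over edges in this proof range over the certified edges with $r_e\le\tau$.
The expected number of candidates is $\sum_er_e/\tau=O(\beta n)$.
By Lemma~\ref{lem:fire}, in expectation $O(\kappa_0\beta n)=O(\tau n)$ of them receive $\sigma_e=0$.

Consider (R1) for some $k\ge1$.
Entries of level at least $k$ are smaller than $\beta_{k-1}^{-18}=\beta_k^{-9}$ in absolute value.
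Let $t=\beta_k^6$, and treat times before $t$ and from $t$ on separately.
The expected sum of the squares of these entries, over all candidates, is at most
\[
\beta_k^{-9}\sum_{s<t}\ \sum_{e=\{u,v\}}\ \sum_w\sqrt{\frac{\beta r_e}{d_w}}\,\bigl(p_u^s(w)+p_v^s(w)\bigr)
\;+\;2\sum_e\|\phi_e^{\ge t}\|^2+2\gamma m .
\]
We have $\sqrt{r_e/d_w}\le r_e+1/d_w$ and $\sum_ud_up_u^s(w)=d_w$.
So the first term is $O(\beta_k^{-9}t\sqrt\beta\,n)=O(n\beta_k^{-2})$.
The other two are $O(n\beta_k^{-2})$ by Lemma~\ref{lem:profile}(c) and~\eqref{eq:gamma}.
Each candidate violating (R1) for $k$ contributes more than $1/(4\beta_k)$, so their expected number is $O(n/\beta_k)$.

Consider (R2) for some $k\le J$.
If an edge $f$ has an entry of level $k$ in column $q$, then $\hat\omega_f\phi_f(q)^2\ge\beta_k^{-36}/4$, by~\eqref{eq:close} and~\eqref{eq:gamma}.
By Lemma~\ref{lem:profile}(b), the probabilities $1/\hat\omega_f$ of these edges sum to at most $8\beta_k^{36}$.
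Condition on $e$ being a candidate.
It has at most $\beta_k^{36}$ entries of level $k$.
By Markov's inequality, it violates (R2) for $k$ with probability at most $\beta_k^{36}(1+8\beta_k^{36})/K_k=O(\beta_k^{-3})$.
Again, the expected number of violating candidates is $O(n/\beta_k)$.

The claim follows, as $\sum_k1/\beta_k=O(\tau)$.
\end{proof}

\begin{cor}\label{cor:size}
The expected number of edges of nonzero final weight is $O(n/\tau^*)$.
\end{cor}
\begin{proof}
At most $n$ edges are not certified, $O(n/\tau^*)$ edges have $r_e>\tau^*$, and in expectation $O(\tau^*n)$ edges are frozen.
Any other edge survives only if its signs in all rounds $\tau\in[r_e,\tau^*]$ are positive.
This has probability $r_e/(2\tau^*)$.
\end{proof}

\subsection{Approximation Factor}

\begin{lem}\label{lem:approx}
For every outcome of the signs, the final weights satisfy $\sum_e\omega_e(Bx)_e^2\in(1\pm\eps)\|Bx\|^2$ for all $x$.
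\end{lem}
\begin{proof}
Let $\|Bx\|=1$, and write $Bx=\Phi y$ with $\|y\|\le1$ by Lemma~\ref{lem:profile}(a).
In round $\tau$, let $a_e=\sqrt{\hat\omega_e}\,(Bx)_e$ for $e\in A$.
Then $a=\sum_kM_ky_k$, where $y_k=y$ for $k\le J$, and $y_{J+1}$ is the projection of $y$ onto the row span of $M_{J+1}$.
If the weighted sum is at most $2$ before the round, then $a$ is admissible.
The round changes the weighted sum by $\sum_{e\in A}\sigma_ea_e^2$.
By Corollary~\ref{cor:error} and induction on the rounds, the total change is never more than
\[
O\Bigl(\sum_{\tau\le\tau^*}\sqrt{\Lambda_\tau\,\tau\ln^3(1/\tau)}\Bigr)
=O\Bigl(\sqrt{(C/\delta)\,\tau^*\ln^3(1/\tau^*)}\Bigr).
\]
Here we used that $\Lambda_\tau\tau=(C/\delta)\sqrt{\tau\tau^*}$ decreases geometrically as $\tau$ is halved.
For sufficiently small $c$, this bound is at most $\eps$.
\end{proof}

\section{The Local Algorithm}\label{sec:local}

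It remains to compute the weight of a single edge.
We begin with the estimates of the first step, which account for the factor $\sqrt n$.

\begin{lem}\label{lem:estimate}
With $\poly\cdot\sqrt n$ queries and operations, $\|z_e\|_1$ can be estimated to within $T^{-1/3}$, with failure probability at most $n^{-10}$.
\end{lem}
\begin{proof}
Let $e=\{u,v\}$, and let $\xi$ be a small constant times $T^{-2/3}$.
We first estimate $p=p_u^T(w)$ for a given $w$.
Run the truncated diffusion from $w$ with threshold $n^{-1/2}$.
For a lazy walk $X_0=u,X_1,\dots$, the variable $\sum_{s=1}^T\bar h_s(X_{T-s})$ lies in $[0,T/\sqrt n]$.
By~\eqref{eq:push}, its mean is $p-h_T(u)$.
By Chernoff's bound, $O(\xi^{-2}T\sqrt n\log n)$ walks determine $p$ to within $\xi(p+1/n)$, with failure probability any desired inverse polynomial in $n$.

Next, note that
\[
\|z_e\|_1=2\,\Exp_w\left[\frac{|p_u^T(w)-p_v^T(w)|}{p_u^T(w)+p_v^T(w)}\right],
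\]
where $w$ is drawn from $(p_u^T+p_v^T)/2$ by running a walk.
The denominator is below $\sqrt\xi/n$ with probability at most $\sqrt\xi$.
Otherwise, the above estimates determine the ratio to within $O(\sqrt\xi)$.
The ratio and its estimate both lie in $[0,1]$, where we read $0/0$ as $0$.
Hence averaging over $O(\xi^{-1}\log n)$ samples of $w$ gives error $O(\sqrt\xi)\le T^{-1/3}$ with the required probability.
\end{proof}

Each edge has its own portion of the shared random string, which supplies its signs and the randomness for Lemma~\ref{lem:estimate}.
Whether an edge is a regular candidate does not depend on which edges were frozen, so it can be decided without recursion.
Write $\rho_\tau=20\ln n/\Lambda_\tau$.
Algorithm~\ref{alg:main} simulates the rounds, and $\textsc{State}(e,\tau^*)$ yields the final weight of $e$.

\begin{algorithm}[t]
\caption{$\textsc{State}(e,\tau)$}\label{alg:main}
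\textbf{Input:} $e\in E$ and a power of two $\tau\le\tau^*$.\\
\textbf{Output:} the weight of $e$ after round $\tau$, and whether $e$ is frozen.
\begin{enumerate}
\item If $\tau<1/\Delta$, return weight $1$, not frozen. Otherwise, call $\textsc{State}(e,\tau/2)$.
\item If $e$ is frozen or is not a candidate in round $\tau$, return this state. If $e$ is an irregular candidate, freeze it and return.
\item Using the links among all regular candidates, collect the other regular candidates $f$ within link distance $2\rho_\tau$ of $e$. Call $\textsc{State}(f,\tau/2)$ for each of them, and discard the frozen ones.
\item Perform the local run of $e$ on the remaining edges. If $\sigma_e=0$, freeze $e$. Otherwise, multiply its weight by $1+\sigma_e$. Return the new state.
\end{enumerate}
\end{algorithm}

\begin{thm}\label{thm:main}
For all $\eps,\delta\in(0,1/2)$, there is a local spectral sparsification algorithm of size
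\[
O\!\left(\frac{n}{\delta\eps^2}\log^3\frac1{\delta\eps}\right)
\]
that uses $(\Delta\log n)^{O(1)}\,n^{1/2+\delta}$ queries and arithmetic operations per edge.
\end{thm}
\begin{proof}
W.h.p., all estimates of Lemma~\ref{lem:estimate} are correct.
The set $A$ consists of regular candidates, so Step~3 finds all of its edges within link distance $2\rho_\tau$ of $e$.
By Lemma~\ref{lem:ball}, Step~4 therefore computes the local run.
Moreover, $A$ and its matrices are independent of the signs of the current round.
By Lemma~\ref{lem:agree}, induction on the rounds, and a union bound, w.h.p.\ the algorithm returns the weights of Section~\ref{sec:general} on all edges simultaneously.
Lemma~\ref{lem:approx} gives the approximation guarantee.

We turn to the complexity.
Computing $\tilde\phi_f$ costs $\poly$, and deciding whether $f$ is a candidate costs $\poly\cdot\sqrt n$.
We also need to list the candidates that have an entry of level at most $J$ in a given column $(t,w)$.
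By~\eqref{eq:gamma}, such an edge $f$ has $|\tilde\phi_f(t,w)|\ge\gamma$.
So one of its endpoints $u$ has $p_u^t(w)\ge\gamma$.
By~\eqref{eq:push}, the truncated diffusion from $w$ with threshold $\gamma/(2T)$ finds all such $u$ at cost $\poly$.
Hence deciding regularity and listing the links of an edge cost $\poly\cdot\sqrt n$.

By Lemmas~\ref{lem:ball} and~\ref{lem:promise}, a call for round $\tau$ makes at most $2\exp(2\rho_\tau)$ recursive calls.
Its local run takes $\poly\cdot\exp(O(\rho_\tau))$ operations.
There are at most $\log_2\Delta$ rounds, and $\sum_\tau\rho_\tau=O(\delta\ln n/C)$.
For sufficiently large $C$, the total cost is thus at most
\[
2^{\log_2\Delta}\cdot\exp\Bigl(O\Bigl(\sum_\tau\rho_\tau\Bigr)\Bigr)\cdot\poly\cdot\sqrt n\le\poly\cdot n^{1/2+\delta}.
\]

Finally, Corollary~\ref{cor:size} bounds the expected size by some $S=O(n/\tau^*)$ with $S\ge n$.
We turn this into a bound that holds w.h.p.\ by repetition, as in~\cite{LL18}.
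Take $O(\log n)$ independent copies of the construction.
Each copy deviates from the above analysis with probability $O(n^{-7})$, so w.h.p.\ none does.
By Markov's inequality, w.h.p.\ some copy has at most $2S$ edges.
Using the shared randomness, sample $O(\Delta\log n)$ positions of the incidence lists.
W.h.p., they distinguish the copies with at most $2S$ edges from those with more than $4S$.
All requests are answered using the first copy that passes this check.
This increases the cost by a factor of $\poly$.
\end{proof}

\end{document}
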